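# The Price of Adaptivity in Robust Testing: An Almost-Linear Equivalence between Huber and Strong Contamination

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many more samples a hypothesis test needs when the adversary corrupting its data may first look at that data. Canonne, Hopkins, Li, Liu and Narayanan found a polynomial gap for Gaussian mean testing at vanishing corruption rates. The general upper bound of Blanc and Valiant turns $n$ samples into $O(n^4\log^2|X|)$ on a domain $X$.

We show that at constant rates the correct exponent of $n$ is $1$. Every testing problem solvable with $n$ samples under Huber contamination is solvable under strong (adaptive) contamination with
$$n^{1+o(1)}\cdot L^5$$
samples, where $L\le\log|X|$ bounds the log-likelihood ratios of the problem. Corruption rates are converted optimally, up to an arbitrarily small slack. A polynomial dependence on $L$ is necessary. For problems with $L=n^{o(1)}$, it follows that robust testers can be made differentially private almost for free, and that robust identity testing is almost as hard as learning to predict the data.

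## 1 Introduction

A *testing problem* consists of two families $\mathcal P_0,\mathcal P_1$ of distributions on a domain $X$. Given samples from an unknown $D$, the tester must decide between

> $\mathbf H_0$: $D\in\mathcal P_0$, and $\mathbf H_1$: $D\in\mathcal P_1$.

A robust tester must succeed even if a fraction of its data is corrupted. Huber's adversary mixes a fixed outlier distribution into $D$. The adaptive adversary reads the whole sample and then rewrites the points of its choice.

Canonne, Hopkins, Li, Liu and Narayanan [CHLLN23] showed that the distinction matters. For suitable parameters, Gaussian mean testing takes $n$ samples against an oblivious adversary and $\tilde\Omega(n^{4/3})$ against an adaptive one. Their corruption rate is polynomially small. Blanc and Valiant [BV25] then showed that $O(n^4\log^2|X|)$ samples always suffice. This leaves open what happens at a fixed rate such as one percent.

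> **Main Question:** *At a constant corruption rate, can hiding the data from the adversary save a polynomial factor in the number of samples?*

We prove that it cannot, unless a single sample can carry polynomially many bits of information. This holds for every testing problem, with no symmetry, convexity or parametric assumption.

### 1.1 Types of Adversaries

We take $X$ finite, although our bound does not depend on its size.

**Huber contamination at rate $\varepsilon$.** The tester receives i.i.d. samples from $(1-\varepsilon)D+\varepsilon R$, for an arbitrary distribution $R$.

**Total variation (TV) contamination at rate $\varepsilon$.** The tester receives i.i.d. samples from an arbitrary $D'$ with $d_{TV}(D,D')\le\varepsilon$.

**Strong contamination at rate $\varepsilon$.** The adversary sees $S\sim D^M$ and hands the tester any $S'$ at Hamming distance $d_H(S,S')\le\varepsilon M$.

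The *error* of a tester is its worst-case probability of answering incorrectly. The non-i.i.d. oblivious model of [CHLLN23] lies between the first and third models, up to fluctuations in the number of corrupted points.

A problem is *$L$-bounded*, for $L\ge1$, if some distribution $U$ satisfies $D\le e^LU$ for all $D\in\mathcal P_0\cup\mathcal P_1$. For $|X|\ge3$ one can always take $L=\log|X|$, and $L$ is often much smaller. For example, Gaussian means of bounded norm have log-likelihood ratios $O(\sqrt{\log M})$ in every dimension, outside events too rare to affect $M$ samples.

### 1.2 Our Results

**Theorem 1.1.** *There is an absolute constant $C$ for which the following holds. Let $(\mathcal P_0,\mathcal P_1)$ be $L$-bounded and let $\varepsilon,\gamma\in(0,1/2)$. Suppose an $n$-sample tester has error at most $1/3$ under either*

*(a) TV contamination at rate $\varepsilon+\gamma$, or*

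*(b) Huber contamination at rate $\frac{2\varepsilon}{1+2\varepsilon}+\gamma$.*

*Then for every integer $r\ge1$ and every*
$$M\ \ge\ (r/\gamma)^{Cr}\,n^{1+1/r}\,L^5,\tag{1}$$
*some deterministic $M$-sample tester has error at most $1/10$ under strong contamination at rate $\varepsilon$.*

For constant $\gamma$, the best choice of $r$ gives $n\,e^{O(\sqrt{\log n\log\log n})}L^5$ samples. The bound is $n^{1+o(1)}$ whenever $L/\gamma=n^{o(1)}$.

Neither rate can be lowered by more than the slack $\gamma$. Indeed, two distributions at distance $d$ are testable under TV contamination at every rate below $d/2$, and under Huber contamination at every rate below $d/(1+d)$. For large $M$, they are not testable under strong contamination at a rate above $d/2$.

In the next two corollaries, an $L$-bounded problem has an $n$-sample tester with error $1/3$ under Huber contamination at rate $\gamma<1/2$. We write $M_0$ for the right side of (1), with a larger constant $C$.

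**Corollary 1.2 (Privacy).** *For every $\alpha>0$, the problem has an $\alpha$-differentially private tester with $O(M_0+1/(\gamma\alpha))$ samples.*

The generic cost of privacy for a non-robust tester is instead the multiplicative factor $O(1/\alpha)$ [ADR18].

**Corollary 1.3 (Learning).** *If $\mathcal P_0=\{D_0\}$, then every prior on $\mathcal P_1$ satisfies $\mathrm{KL}(\mathbb E D^M\,\|\,D_0^M)\ge\gamma^2M/20$ for all $M\ge M_0$.*

Equivalently, the Bayes predictor beats $D_0$ by $\gamma^2/20$ nats per sample on average. One can therefore prove a Huber lower bound by bounding a single divergence, without designing any outliers.

Finally, the factor $L^5$ cannot be replaced by $L^c$ for any $c<1/2$.

**Theorem 1.4.** *For all large $N$ there is a problem with $\log|X|=O(N)$ that is solvable with $O(\sqrt N)$ samples under TV contamination at rate $0.02$, but needs $\Omega(N)$ samples under strong contamination at rate $0.01$.*

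Theorem 1.1 is information-theoretic and does not preserve running time. We leave open the best exponent of $L$, and whether $n^{o(1)}$ can be made polylogarithmic.

### 1.3 Related Work

**Adaptive and Oblivious Adversaries.** Blanc, Lange, Malik and Tan [BLMT22] proved equivalences for additive noise and for statistical query algorithms. The quartic theorem of [BV25] is broader than ours: it covers all tasks and cost functions, is efficient, and needs no slack. At that level of generality a quadratic loss is unavoidable, as [BV25] show for adversaries that only delete points. Our proof depends on the oblivious adversary's ability to add points.

Vallinayagam, Pensia and Jog [VPJ26] obtain constant-factor equivalences, with slack in the rate, when each hypothesis is a single distribution. Lechner, Bie and Kamath [LBK25] separate oblivious and adaptive additive noise on an infinite domain. Like their construction, Theorem 1.4 uses samples that encode the distribution.

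**Robust and Tolerant Testing.** Robustness at a constant rate is known to erase most of the advantage of testing over learning for uniformity [VV11], Gaussian means [DKS17] and Gaussian covariances [DK21]. Each of those proofs builds a special adversary. Corollary 1.3 gives a general principle, at the cost of a factor $n^{o(1)}$.

**Tools.** Lemma 5.2 is a form of Poisson moment matching [VV11, WY19]. Lemma 6.2 uses pinning, or correlation rounding [Mon08, RT12], which [BV25] applied to adaptive adversaries. Section 6.3 uses a union bound over added points, in the spirit of [BLMT22]. Closedness, defined in Section 3, is a strong data processing inequality in the form of [AGKN13]. Corollary 1.2 uses the robustness-to-privacy transformation of [HKMN23, AUZ23].

### 1.4 Overview of Techniques

We turn a successful adaptive attack into a Huber attack. After some reductions, the adaptive attack gives coupled samples from the two hypotheses that differ in very few places. Think of them as $A$ and $A+B$, where $B$ is small and depends on $A$.

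**Reproducing the dependence.** An oblivious adversary cannot see $A$. It can, however, draw its own independent copies of $(A,B)$ and add $tA+\theta B$ for each copy. It must keep $t$ small, but it can afford a very large $\theta$. Cumulants are polynomials in $(t,\theta)$, and they add over independent copies. By extrapolation, $r^2$ copies can cancel the effect of $B$ on all moments of order below $r$.

**When moments suffice.** Matching $r$ moments does not ordinarily fool a tester with $n\gg r$ samples. We show that it does if the coupling is *closed*, meaning that a small random subsample reveals little about any property of the whole sample. Every acceptance probability is then very close to a polynomial of degree below $r$.

**Obtaining closedness.** Conditioning makes a coupling closed, but it destroys the independence of the samples. Resampling a few points restores independence, but it destroys closedness. We alternate the two operations. The subsample sees only a small fraction of each repair, so the damage shrinks geometrically while the sample size stays fixed.

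## 2 Preliminaries and Notation

Logarithms are natural, and $|\mu|$ is the mass of a measure $\mu$. We write $\mathrm{KL}(S\|P\mid C)$ for the expected divergence of the law of $S$ given $C$ from $P$. If $P$ depends only on $C$, then
$$\mathrm{KL}(S\|P\mid C,V)=\mathrm{KL}(S\|P\mid C)+I(V;S\mid C).\tag{2}$$

**Fact 2.1** [Mar86]. *Any law $P$ on $X^m$ can be coupled with a product law $R$ so that $\mathbb E\,d_H\le\sqrt{m\,\mathrm{KL}(P\|R)/2}$.*

**Fact 2.2.** *For a random sequence $\omega$ of length $m$, $\sum_i\mathrm{KL}(\omega_i\|R)\le\mathrm{KL}(\omega\|R^m)$. If $J$ is independent of $\omega$ and contains each index with probability $\rho$, then $\mathrm{KL}(\omega_J\|R^J\mid J)\le\rho\,\mathrm{KL}(\omega\|R^m)$.*

Both parts follow from the chain rule and (2).

For a measure $\mu$ on $X$, $\mathrm{Poi}(\mu)\in\mathbb N^X$ has independent Poisson coordinates with means $\mu(x)$. If $\mu$ is random, it is drawn first. For a multi-index $a\in\mathbb N^X$, $\nabla^a$ denotes the iterated forward difference.

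**Fact 2.3.** *We have $d_{TV}(\mathrm{Poi}(\mu),\mathrm{Poi}(\mu'))\le\|\mu-\mu'\|_1$, and $d_{TV}(\mathrm{Bin}(m,p),\mathrm{Poi}(mp))\le p$ [BH84]. For $G$ of polynomial growth and $Z\sim\mathrm{Poi}(\mu)$, we have $\partial_\mu^a\,\mathbb EG(Z)=\mathbb E\nabla^aG(Z)$ and the Parseval identity [LP11]*
$$\mathbb E\,G(Z)^2=\sum_a\frac{\mu^a}{a!}\big(\mathbb E\nabla^aG(Z)\big)^2.\tag{3}$$

**Definition 2.4.** A *$\delta$-coupling of length $m$* between families $\mathcal Q_0,\mathcal Q_1$ is a finitely supported random tuple $(D_0,D_1,S_0,S_1)$ such that $D_b\in\mathcal Q_b$, $S_b\sim D_b^m$ given $D_b$, and $\mathbb E\,d_H(S_0,S_1)\le\delta m$.

In Sections 3–5 we assume $\ell:=\log|X|\ge1$.

## 3 Reducing to "Closed" Couplings

A *state* is a finitely supported random tuple $\zeta=(D_0,D_1,S_0,S_1)$ with $S_b\in X^m$. Let $J\subseteq[m]$ contain each index independently with probability $\rho$, independently of everything else. The *view* of $\zeta$ is $Y=(J,S_{0,J},S_{1,J})$.

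Given finite-valued side information $W$, the *distortion* of $\zeta$ is
$$\Delta=\sum_{b=0,1}\mathrm{KL}(S_b\|D_b^m\mid W,D_b).$$
The state is *$(\kappa,\beta)$-closed given $W$* if every finite-valued $V$, jointly distributed with $(W,\zeta)$, satisfies
$$I(V;Y\mid W)\le\kappa\,I(V;\zeta\mid W)+\beta.$$
When $\beta=0$ we say *$\kappa$-closed*.

**Theorem 3.1.** *Let $\delta,\kappa\in(0,1)$, and put $T=\lceil\log_2(10^5m)\rceil$ and $\rho=\delta^2\kappa/(16\ell T^2)$. Suppose $\mathcal Q_0,\mathcal Q_1$ have a $\delta$-coupling of length $m$. Then there is a $\kappa$-closed state, with no side information, such that:*

1. *$D_b$ is a Huber contamination at rate $\delta$ of a member of $\mathcal Q_b$;*
2. *the distortion is at most $3\cdot10^{-5}$;*
3. *$\mathbb E\,d_H(S_0,S_1)\le12\delta m$.*

### 3.1 Conditioning and Repairing

**Lemma 3.2 (Conditioning).** *Suppose that, given $W$, the state has distortion zero and is $(\kappa,\beta)$-closed. For every $\kappa'>\kappa$ there is $V$ such that, given $(W,V)$, it is $\kappa'$-closed and has distortion at most $2\beta/(\kappa'-\kappa)$.*

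*Proof.* Choose $V$ to maximize $I(V;Y\mid W)-\kappa'I(V;\zeta\mid W)$. For each value of $W$, this quantity is the average of a continuous function of the posterior law of $\zeta$. By Carathéodory's theorem and compactness, a finite-valued maximizer exists.

Comparing $V$ with any $(V,V')$ and applying the chain rule proves $\kappa'$-closedness. The maximum is nonnegative, so $I(V;\zeta\mid W)\le\beta/(\kappa'-\kappa)$. By (2), the new distortion is $\sum_bI(V;S_b\mid W,D_b)\le2I(V;\zeta\mid W)$. ∎

**Lemma 3.3.** *Let $\zeta$ be $\kappa$-closed given $W$, with $\rho\le\kappa$. For every random sequence $\omega$ of length $m$, every distribution $R$ and every $V$,*
$$I(V;Y,\omega_J\mid W)\le\kappa\,I(V;\zeta,\omega\mid W)+\rho\,\mathrm{KL}(\omega\|R^m\mid W,\zeta).$$

*Proof.* By (2) and Fact 2.2,
$$
\begin{aligned}
I(V;\omega_J\mid Y,W)&\le\mathrm{KL}(\omega_J\|R^J\mid V,W,\zeta,J)\\
&\le\rho\,\mathrm{KL}(\omega\|R^m\mid W,\zeta)+\rho\,I(V;\omega\mid W,\zeta).
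\end{aligned}
$$
Add the inequality $I(V;Y\mid W)\le\kappa I(V;\zeta\mid W)$. ∎

**Lemma 3.4 (Repair).** *Suppose that, given $W$, the state $\zeta$ is $\kappa$-closed with distortion $\Delta$, and that $\rho\le\kappa$. Let $u$ be uniform on $X$ and let $\sigma\in(0,1)$. There is a state $\zeta'$ with $D_b'=(1-\sigma)D_b+\sigma u$ that, given $W$, has distortion zero and is $(\kappa,4\rho\ell\Delta/\sigma)$-closed. Moreover,*
$$\sum_b\mathbb E\,d_H(S_b,S_b')\le2\sigma m+2\Delta/\sigma.$$

*Proof.* Fix $b$ and $i$. Let $p=D_b$, and let $\lambda$ be the law of $S_{b,i}$ given $(W,D_b,S_{b,<i})$. Put
$$e=((1-\sigma)p-\lambda)_+,\qquad\chi=\sum_x\frac{(\lambda(x)-p(x))^2}{\max(\lambda(x),p(x))}.$$
Taylor's theorem for $s\log s$ gives $\chi\le2\,\mathrm{KL}(\lambda\|p)$. Wherever $e>0$ we have $p-\lambda\ge\sigma p$, so $|e|\le\chi/\sigma$.

Using fresh randomness, keep $x=S_{b,i}$ with probability $k(x)=\min(1,(1-\sigma)p(x)/\lambda(x))$. Otherwise replace it by a draw from $(\sigma u+e)/(\sigma+|e|)$.

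The retained mass is $(1-\sigma)p-e$. Hence replacement has probability $\sigma+|e|$, and the output has law $D_b'$. This remains true given the earlier outputs on side $b$, since they depend only on $(W,D_b,S_{b,<i})$ and fresh randomness. So the new distortion is zero. By the chain rule, the expectations of $\mathrm{KL}(\lambda\|p)$ sum to $\Delta$ over all $b,i$, which proves the Hamming bound.

Let $\omega_{b,i}\in X\cup\{\mathrm{keep}\}$ record the edit. Let $R$ equal "keep" with probability $1-\sigma$ and a uniform point otherwise. Averaged over $x\sim\lambda$, the divergence of $\omega_{b,i}$ from $R$ has two parts.

The replacement point contributes at most $|e|\ell$, by convexity. The decision to replace contributes at most its $\chi^2$-divergence,
$$\sum_x\lambda(x)\frac{(1-\sigma-k(x))^2}{\sigma(1-\sigma)}\le\frac\chi\sigma.$$
To check this inequality, note that the summand equals $(1-\sigma)(\lambda-p)^2/(\sigma\lambda)$ when $\lambda\ge(1-\sigma)p$. Otherwise it is at most $\sigma p\le(p-\lambda)^2/(\sigma p)$.

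The edits are independent given $(W,\zeta)$. Thus $\omega_i=(\omega_{0,i},\omega_{1,i})$ satisfies $\mathrm{KL}(\omega\|(R^2)^m\mid W,\zeta)\le4\ell\Delta/\sigma$.

Finally, given $V$ jointly distributed with $(W,\zeta')$, take it conditionally independent of $(\zeta,\omega)$. Then $I(V;\zeta,\omega\mid W)=I(V;\zeta'\mid W)$. The new view is a function of $(Y,\omega_J)$, so Lemma 3.3 gives the claimed closedness. ∎

*Proof of Theorem 3.1.* Put $\sigma=\delta/T$ and $\kappa_0=\kappa/T$. The given coupling is $(0,2\rho m\ell)$-closed, because $H(Y\mid J)\le2\rho m\ell$. Lemma 3.2 makes it $\kappa_0$-closed, with distortion
$$\Delta_1\le4\rho m\ell/\kappa_0=\delta\sigma m/4.$$

Given a $j\kappa_0$-closed state of distortion $\Delta_j$, apply Lemma 3.4 and then Lemma 3.2. The result is $(j+1)\kappa_0$-closed, with
$$\Delta_{j+1}\le\frac{8\rho\ell}{\sigma\kappa_0}\Delta_j\le\frac{\Delta_j}2.$$
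At $j=T$ the distortion is at most $10^{-5}$, and the added contamination is at most $T\sigma=\delta$. The expected Hamming distance is at most $\delta m+2T\sigma m+4\Delta_1/\sigma\le4\delta m$.

By Markov's inequality, some value $w$ of the side information satisfies items 2 and 3. Condition on it. Closedness persists, as one sees by taking $V$ constant outside $\{W=w\}$. ∎

### 3.2 Closedness Implies Concentration

**Lemma 3.5.** *Suppose $I(V;Y)\le\kappa I(V;\zeta)$ for every function $V$ of $\zeta$. If $F$ takes values in $[0,1]$ and $\psi=\mathbb E[F(Y)\mid\zeta]$, then for all $s>0$,*
$$\Pr(|\psi-\mathbb E\psi|>s)\le6e^{-2s^2/\kappa}.\tag{4}$$

*Proof.* Let $V$ indicate the event $\psi>\mathbb E\psi+s$, which has probability $p$. Pinsker's inequality gives $2s^2p\le I(V;Y)\le\kappa H(V)\le\kappa p\log(e/p)$. Hence $p\le e^{1-2s^2/\kappa}$. The lower tail is symmetric. ∎

## 4 Trading Dependent Corruptions for Independent Noise

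Fix $r\ge4$ and $\gamma\in(0,1/2)$, and write $\Gamma=(r/\gamma)^r$. All implied constants are absolute.

A finitely supported random pair $(A,B)$ of measures on $X$ is *$(H,\kappa)$-stable* if (4) holds for every function of the form
$$\psi=\mathbb E[F(\mathrm{Poi}(HA),\mathrm{Poi}(HB))\mid A,B],\qquad0\le F\le1.$$
Here the two Poisson samples are independent given $(A,B)$.

**Theorem 4.1.** *For every $Q_0\ge1$ there are $H\le\Gamma^{O(1)}Q_0^{4/r}$ and $\kappa\in(0,1)$, with $1/\kappa\le\Gamma^{O(1)}\log(Q_0|X|)$, such that the following holds. If $(A,B)$ is $(H,\kappa)$-stable and $|A|+|B|\le Q_0$, then there are random measures $N,N'$, independent of $(A,B)$, with*
$$d_{TV}\big(\mathrm{Poi}(A+N),\mathrm{Poi}(A+B+N')\big)\le0.01$$
*and $\mathbb E|N|,\ \mathbb E|N'|\le10^{-5}\gamma\,\mathbb E|A|+\Gamma^{O(1)}\,\mathbb E|B|$.*

### 4.1 When Matching Moments Suffices

**Lemma 4.2.** *Let $K\ge8r$ and $Q\ge1$. Let $\Lambda,\Lambda'$ be finitely supported random measures of mass at most $Q$, with the same moments of order less than $r$. Suppose that for every $F\subseteq\mathbb N^X$, and for both $\mu=\Lambda$ and $\mu=\Lambda'$,*
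$$\big|\Pr(\mathrm{Poi}(K\mu)\in F\mid\mu)-\Pr(\mathrm{Poi}(K\Lambda)\in F)\big|\le1/4$$
*except with probability $\xi$. Then*
$$d_{TV}(\mathrm{Poi}(\Lambda),\mathrm{Poi}(\Lambda'))\le2(8r/K)^{r/2}+12\xi(24KQ|X|)^r.$$

*Proof.* Fix $f:\mathbb N^X\to[0,1]$ and let $v(\mu)=\mathbb Ef(\mathrm{Poi}(\mu))$. Let $G_0(y)$ be the expected value of $f$ after each point of $y$ is kept with probability $1/K$. Then $v(\mu)=\mathbb EG_0(\mathrm{Poi}(K\mu))$.

*Choosing a polynomial.* Put
$$P(\mu)=\sum_{|a|<r}c_a\frac{\mu^a}{a!},\qquad G(y)=G_0(y)-\sum_{|a|<r}c_aK^{-|a|}\binom ya,$$
so that $\mathbb EG(\mathrm{Poi}(K\mu))=v(\mu)-P(\mu)$. For $|a|<r$,
$$K^{|a|}\nabla^aG(y)=K^{|a|}\nabla^aG_0(y)-c_a-\sum_{b>a}c_bK^{-|b-a|}\binom y{b-a}.\tag{5}$$
Choose the $c_a$ in decreasing order of $|a|$, so that $0$ is a median of $\nabla^aG(\mathrm{Poi}(K\Lambda))$.

Call $\mu$ *good* if, for each $|a|<r$, the variable $\nabla^aG(\mathrm{Poi}(K\mu))$ is nonnegative with probability at least $1/4$ and nonpositive with probability at least $1/4$. By hypothesis, each of $\Lambda,\Lambda'$ is good except with probability $2|X|^r\xi$.

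*The error at a good measure.* Fix a good $\mu$, and put
$$g_a=\mathbb E\nabla^aG(\mathrm{Poi}(K\mu)),\qquad E_s=\sum_{|a|=s}\frac{(K\mu)^a}{a!}g_a^2.$$
For $|a|<r$, Chebyshev's inequality and (3) give
$$g_a^2\le4\operatorname{Var}(\nabla^aG)=4\sum_{b\ne0}\frac{(K\mu)^b}{b!}g_{a+b}^2.$$
Summing over $|a|=s$ and using Vandermonde's identity, we obtain
$$E_s\le4\sum_{t>s}\binom tsE_t\qquad(s<r).\tag{6}$$

For $|a|\ge r$ the polynomial disappears, and $g_a=K^{-|a|}\mathbb E\nabla^af(\mathrm{Poi}(\mu))$. Applying (3) to $f$ shows that $\sum_{t\ge r}K^tE_t\le1$.

Now iterate (6), starting from $s=0$, until the index is at least $r$. This takes $k\le r$ steps. Along a chain that ends at $t$, the binomial coefficients multiply to a multinomial coefficient with $k$ parts, and these coefficients sum to at most $k^t$. Therefore
$$(v(\mu)-P(\mu))^2=E_0\le r4^r\sum_{t\ge r}r^tE_t\le(8r/K)^r.$$

*The error elsewhere.* Let $C_s=\max_{|a|=s}|c_a|$. With probability at least $2/3$, the sample $\mathrm{Poi}(K\Lambda)$ has at most $3KQ$ points. So (5) and the choice of medians give
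$$C_s\le(2K)^s+\sum_{j\ge1}C_{s+j}\frac{(3Q)^j}{j!}.$$
Downward induction yields $C_s\le(2K)^r(12Q)^{r-s}$. Hence $|v-P|\le3(24KQ)^r$ at every measure of mass at most $Q$.

Since $\mathbb EP(\Lambda)=\mathbb EP(\Lambda')$, the two error bounds prove the lemma. ∎

### 4.2 Constructing the Noise

*Proof of Theorem 4.1.* Put $t=10^{-5}\gamma/r^3$ and $\Theta=(3r/t)^r$. Lagrange interpolation gives numbers $\alpha_1,\dots,\alpha_r$ with $|\alpha_i|\le t^{-(r-1)}$ and
$$\sum_{i=1}^r\alpha_i(it)^c=1\qquad(0\le c<r).$$
For $i,j\in[r]$ and $\tau\in[0,1]$, define $\theta_{ij}(\tau)$ by
$$\theta_{ij}(0)=j\Theta,\qquad\dot\theta_{ij}=-\alpha_i\prod_{k\ne j}\frac{\tau-\theta_{ik}}{\theta_{ij}-\theta_{ik}}.$$
As long as $|\theta_{ij}-j\Theta|\le\Theta/4$ for all $i,j$, each factor has absolute value at most $3r$. Then $|\dot\theta_{ij}|\le(3r/t)^{r-1}<\Theta/4$. So the solution exists and stays in this range throughout $[0,1]$.

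The product above is a Lagrange basis polynomial evaluated at $\tau$. Hence, for $0\le c<r$ and $1\le b\le r$,
$$\frac d{d\tau}\Big(\tau^b+\sum_{i,j}(it)^c\theta_{ij}^b\Big)=b\tau^{b-1}\Big(1-\sum_i\alpha_i(it)^c\Big)=0.\tag{7}$$

Take independent copies $(A_{ij},B_{ij})$ of $(A,B)$, and set
$$N_\tau=\sum_{i,j}\big(it\,A_{ij}+\theta_{ij}(\tau)B_{ij}\big),\qquad\Lambda_\tau=A+\tau B+N_\tau.$$
We take $N=N_0$ and $N'=N_1$. Their expected masses are at most $r^3t\,\mathbb E|A|+2r^3\Theta\,\mathbb E|B|$, as required.

The order-$s$ cumulant tensor of $xA+yB$ is a homogeneous polynomial of degree $s$ in $(x,y)$, and cumulants add over independent summands. By (7), the cumulants of $\Lambda_\tau$ of order less than $r$ do not depend on $\tau$. Neither do its moments of those orders.

Set
$$Q=3r^3\Theta Q_0,\qquad K=64r^2(3600Q)^{4/r},\qquad H=2r\Theta K,\qquad1/\kappa=Cr^5\log(KQ|X|).$$
Both $|\Lambda_\tau|$ and $\|\dot\Lambda_\tau\|_1$ are at most $Q$.

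Fix $F$ and $\tau$. Consider the Doob martingale of $\Pr(\mathrm{Poi}(K\Lambda_\tau)\in F\mid\Lambda_\tau)$ as the $r^2+1$ pairs are revealed one at a time. Every coefficient in $K\Lambda_\tau$ is at most $H$. By Poisson thinning, each increment, given the past, therefore has the form $\psi-\mathbb E\psi$ from the definition of stability. Apply (4) with $s=1/(16r^2)$ to each increment. The total deviation is at most $1/8$, except with probability
$$\xi=12r^2e^{-1/(128r^4\kappa)}.$$

Changing $\tau$ by at most $1/(8KQ)$ changes the conditional probability by at most $1/8$, by Fact 2.3. So Lemma 4.2 applies to consecutive points of a grid on $[0,1]$ with at most $9KQ$ steps. Summing over the steps,
$$d_{TV}(\mathrm{Poi}(\Lambda_0),\mathrm{Poi}(\Lambda_1))\le18KQ(8r/K)^{r/2}+108KQ\,\xi(24KQ|X|)^r.$$
Since $K^{r/2-1}\ge K^{r/4}=3600Q(8r)^{r/2}$, the first term is at most $0.005$. So is the second, when $C$ is large enough. ∎

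## 5 Simulating Small Adaptive Corruptions in the Huber Model

**Theorem 5.1.** *There are absolute constants $C_1,C_2$ for which the following holds. Let $\delta=\Gamma^{-C_1}$ and $m\ge\Gamma^{C_2}n^{1+5/r}\ell^3$. If $\mathcal Q_0,\mathcal Q_1$ have a $\delta$-coupling of length $m$, then no $n$-sample tester for them has error at most $0.4$ under Huber contamination at rate $\gamma$.*

Poisson sampling from a dataset produces repeated points. We first choose random weights under which these repetitions look like Huber noise. Put $a=1000n$ and $y_1=10^{-4}\gamma2^{-r}$.

**Lemma 5.2.** *There is a finitely supported law of weights $\omega_i$, with $0<\omega_i\le w:=2ar/(my_1)$ and $m\,\mathbb E\omega_i\le2a$, that has the following property. For every $D$ there is a random measure $R_D$, with $\mathbb E|R_D|\le10^{-4}\gamma a$, such that for $S\sim D^m$ and independent i.i.d. weights,*
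$$d_{TV}\Big(\mathrm{Poi}\Big(\sum_i\omega_i\delta_{S_i}\Big),\ \mathrm{Poi}(aD+R_D)\Big)\le w+2aw^r.$$

*Proof.* Let $y_j=j-1$ for $2\le j\le r$. Let $\lambda_j=\prod_{k\ne j}y_k/(y_k-y_j)$ be the coefficients for Lagrange extrapolation to $0$. They sum to $1$, and $\lambda_1>0$. For $j\ge2$ we have $|\lambda_j|\le2y_1\binom{r-1}{j-1}$. Hence their negative and positive parts satisfy $\sum\lambda_j^-\le10^{-4}\gamma$ and $\sum\lambda_j^+\le2$.

Put $h=(a/m)\sum_j\lambda_j^+/y_j$ and $w_j=hy_j\le w$. Let $\omega_i=w_j$ with probability $a\lambda_j^+/(mw_j)$.

Write $\pi_s$ for the Poisson$(s)$ law restricted to the positive integers, and put $\nu^\pm=a\sum_j\lambda_j^\pm\pi_{w_j}/w_j$. For a measure $\nu$ on the positive integers, form a multiset $\mathrm{CP}(\nu)$ as follows: for each $k$, draw $\mathrm{Poi}(\nu(k))$ points from $D$ and include each of them $k$ times.

In the weighted sample, each index contributes $k\ge1$ copies of its point with probability $\nu^+(k)/m$. These probabilities sum to at most $w$. By Fact 2.3, the weighted sample is within $w$ of $\mathrm{CP}(\nu^+)$.

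On the other hand, $\mathrm{CP}(a\delta_1+\nu^-)$ has the law of $\mathrm{Poi}(aD+R_D)$. Here $R_D$ has $\mathrm{Poi}(a\lambda_j^-/w_j)$ atoms of weight $w_j$ for each $j$, placed according to $D$.

It remains to compare the two intensities. Let $|\varphi|\le1$ with $\varphi(0)=0$, and put $g(s)=\mathbb E\varphi(\mathrm{Poi}(s))/s$. Then $g(0)=\varphi(1)$ and $|g^{(r)}|\le2^{r+1}$. The Lagrange remainder formula gives
$$\Big|g(0)-\sum_j\lambda_jg(w_j)\Big|\le\frac{2^{r+1}w^r}{r!}\le2w^r.$$
Thus $\|\nu^+-\nu^--a\delta_1\|_1\le2aw^r$, and Fact 2.3 finishes the proof. ∎

*Proof of Theorem 5.1.* Put $Q_0=2mw=\Gamma^{O(1)}n$. Take $H,\kappa$ from Theorem 4.1, and then $\rho,\zeta$ from Theorem 3.1. For $C_2$ large enough in terms of $C_1$, we have
$$2Hw\le\rho,\qquad w+2aw^r\le0.01.\tag{8}$$
Indeed, the first condition asks that $m/\log^2m\ge\Gamma^{O(1)}n^{1+4/r}\ell(\ell+\log n)$. This follows from our bound on $m$, since $\log^3(en)=O(r^3n^{1/r})$. The second holds because $w\le\Gamma^{O(1)-C_2}n^{-5/r}$.

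Draw the weights independently of $\zeta$, and define
$$A_b=\sum_i\omega_i\delta_{S_{b,i}},\qquad B_b=\sum_{i:\,S_{0,i}\ne S_{1,i}}\omega_i\delta_{S_{1-b,i}}.$$
Then $A_0+B_0=A_1+B_1$, and this measure has mass at most $Q_0$. Also $\mathbb E|A_b|\le2a$ and $\mathbb E|B_b|\le24\delta a$.

*Stability.* Apply Lemma 3.3 with $R$ the law of a weight. It shows that $(\zeta,\omega)$, with the view $(Y,\omega_J)$, satisfies the hypothesis of Lemma 3.5.

Each index contributes to $(\mathrm{Poi}(HA_b),\mathrm{Poi}(HB_b))$ independently, and with probability at most $2Hw\le\rho$. So this pair can be simulated from the view: indices outside $J$ contribute nothing, and for $i\in J$ we divide the probability of each nonzero contribution by $\rho$. Hence $(A_b,B_b)$ is $(H,\kappa)$-stable.

*The attack.* Theorem 4.1 supplies noises $N_b,N_b'$, which we take to be mutually independent. Each of
$$\mathrm{Poi}(A_0+N_0+N_1')\quad\text{and}\quad\mathrm{Poi}(A_1+N_1+N_0')$$
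is within $0.01$ of $\mathrm{Poi}(A_0+B_0+N_0'+N_1')$.

By Pinsker's inequality, making $S_b$ exactly i.i.d. given $D_b$ costs at most $0.01$ on each side. By (8), applying Lemma 5.2 costs another $0.01$. With $R_b=R_{D_b}+N_b+N'_{1-b}$, we obtain
$$d_{TV}\big(\mathrm{Poi}(aD_0+R_0),\mathrm{Poi}(aD_1+R_1)\big)\le0.06.\tag{9}$$

For $C_1$ large, $\mathbb E|R_b|\le10^{-3}\gamma a$ and $\delta\le\gamma/2$. So, except with probability $0.002$, the normalization of $aD_b+R_b$ is a rate-$\gamma$ Huber contamination of a member of $\mathcal Q_b$. The Poisson sample has at least $n$ points, again except with probability $0.002$.

Given the measure, $n$ randomly chosen points of the sample are i.i.d. from its normalization. A tester with error at most $0.4$ would therefore distinguish the laws in (9) with advantage at least $0.19$, a contradiction. ∎

## 6 The Sample Complexity under Strong Contamination

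We now prove Theorem 1.1. Suppose that its hypothesis holds and its conclusion fails. It suffices to treat $r\ge4$ with the exponent $1+6/r$, and then to replace $r$ by $6r$.

Let $\Gamma$ and $\delta_0=\Gamma^{-C_1}$ be the parameters of Theorem 5.1 for the rate $\gamma/2$. Put
$$\delta=\min(\delta_0/44,\ \gamma/10^4),\qquad m=\lceil\Gamma^{C_3}n^{1+6/r}L^3\rceil,$$
with $C_3$ large. In particular, $m\ge\delta^{-2}$. By (1), we may assume that $M\ge3mL^2/\delta^4$.

### 6.1 Extracting Hard Priors

**Lemma 6.1.** *There is a finitely supported $(D_0,D_1,S_0,S_1)$ with $D_b\in\mathcal P_b$ and $d_H(S_0,S_1)\le2\varepsilon M$ always, such that $\mathrm{KL}(S_b\|D_b^M\mid D_b)\le3$ for both $b$.*

*Proof.* Let $k=\lfloor\varepsilon M\rfloor$. For $\phi:X^M\to[0,1]$ and finite mixtures $P_b$ of the laws $D^M$ with $D\in\mathcal P_b$, consider the risk
$$\mathbb E_{S\sim P_0}\max_{d_H(S,S')\le k}\phi(S')+\mathbb E_{S\sim P_1}\max_{d_H(S,S')\le k}(1-\phi(S')).$$
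If some $\phi$ always had risk at most $1/20$, thresholding it at $1/2$ would give error at most $1/10$. The risk is convex in $\phi$ and affine in $(P_0,P_1)$. By the minimax theorem, some pair $P_0,P_1$ therefore gives every $\phi$ risk greater than $1/20$.

Form a bipartite graph on two copies of $X^M$, with vertex weights $P_0$ and $P_1$, joining sequences at distance at most $2k$. Given a vertex cover, the uncovered vertices on the two sides have disjoint $k$-neighborhoods. This yields a test whose risk is at most the weight of the cover. Hence every cover has weight greater than $1/20$.

By max-flow min-cut, the edges carry a measure of mass greater than $1/20$ whose marginals are at most $P_0$ and $P_1$. Normalize it, and draw $D_b$ from its posterior given $S_b$ under $P_b$. The law of $(D_b,S_b)$ is at most $20$ times its original law, and $\log20<3$. ∎

**Lemma 6.2.** *There are finitely supported priors $\nu_b$ on $\mathcal P_b$, with means $U_b=\mathbb E_{\nu_b}D$, such that*
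$$\mathrm{KL}(\mathbb E_{\nu_b}D^m\|U_b^m)\le3\delta^2m,\qquad d_{TV}(U_0,U_1)\le2\varepsilon+6\delta.$$

*Proof.* Take the tuple from Lemma 6.1. Let $W_j$ consist of the first $j$ terms of a fresh i.i.d. sequence from $D_0\otimes D_1$, and put $U_b^j=\mathbb E[D_b\mid W_j]$.

The function $g(j)=\sum_b\mathbb E\,\mathrm{KL}(U_b^j\|U)$ is nondecreasing and lies in $[0,2L]$. Hence $g(j+m)-g(j)\le\delta^2$ for some $j\le2mL/\delta^2$. By the chain rule and (2),
$$\sum_b\mathbb E\,\mathrm{KL}\big(\mathbb E[D_b^m\mid W_j]\,\big\|\,(U_b^j)^m\big)\le\sum_{i<m}\big(g(j+i)-g(j)\big)\le\delta^2m.$$

Given $D_b$, only the $j$ draws from $D_{1-b}$ carry information about $S_b$. So $I(W_j;S_b\mid D_b)\le jL$, and $\mathrm{KL}(S_b\|D_b^M\mid D_b,W_j)\le3+jL$.

Let $i$ be uniform in $[M]$. By Fact 2.2, Pinsker's inequality and convexity, the law of $S_{b,i}$ given $W_j$ has expected distance at most $\sqrt{(3+jL)/(2M)}\le\delta$ from $U_b^j$. The two such laws are always within $2\varepsilon$ of each other. By Markov's inequality, the posteriors for some value of $W_j$ satisfy both claims. ∎

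### 6.2 Equalizing the Means

Let $d=d_{TV}(U_0,U_1)$. Define a Markov kernel $\Phi_b$ that sometimes replaces a point $x$ by a draw from $(U_{1-b}-U_b)_+/d$. If $d=0$, it does nothing.

In case (b) of the theorem, the replacement probability is $d/(1+d)$. Both means become $\max(U_0,U_1)/(1+d)$, and the Huber rate used is at most $\frac{2\varepsilon}{1+2\varepsilon}+6\delta$.

In case (a), the replacement probability is $q_b(x)=\frac12(1-U_{1-b}(x)/U_b(x))_+$. Both means become $(U_0+U_1)/2$. The TV cost for a given $D$ is at most $\mathbb E_Dq_b$.

To bound this cost, couple $\mathbb E_{\nu_b}D^m$ with $U_b^m$ by Fact 2.1 and compare the empirical averages of $q_b\in[0,1/2]$. This gives
$$\mathbb E_{\nu_b}\big|\mathbb E_Dq_b-d/2\big|\le\delta+m^{-1/2}\le2\delta.$$
So the cost is at most $\varepsilon+\gamma/2$ with probability at least $0.999$.

From now on, $\nu_b$ denotes the prior after $\Phi_b$ is applied. Let $U'$ be the common mean, and let $P_b=\mathbb E_{\nu_b}D^m$. In both cases:

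- $\mathrm{KL}(P_b\|U'^m)\le3\delta^2m$, by data processing.
- Every $D$ satisfies $D\le B\bar U$, where $B=2e^L$ and $\bar U=(U\Phi_0+U\Phi_1)/2$.
- With probability at least $0.999$, $D$ is *admissible*: the given tester answers $b$ with probability at least $2/3$ on every Huber contamination of $D$ at rate $\gamma/2$.

### 6.3 Shrinking the Domain

Let $N=\lceil(Bm)^{10}\rceil$, and draw $x_1,\dots,x_N$ i.i.d. from $\bar U$. For $D\sim\nu_b$, put each index $i$ in a set $I$ independently with probability $D(x_i)/(B\bar U(x_i))$. Let $\hat D$ be uniform on $I$. Then $|I|\sim\mathrm{Bin}(N,1/B)$. Given $(D,I)$, the points are independent, and those indexed by $I$ have law $D$.

Call the outcome *good* if the following three conditions hold:

1. $D$ is admissible.
2. $|I|\ge(1-1/m)N/B$.
3. Whenever some inputs of the tester are fixed to points among the $x_i$, drawing the others as $x_i$ with $i\sim\hat D$, rather than from $D$, changes its acceptance probability by at most $0.01$.

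There are $(N+1)^n$ ways to fix inputs. For each one, condition on $D$, $I$ and the fixed points. The acceptance probability then has bias at most $2n^2/|I|$. Changing one point indexed by $I$ changes it by at most $n/|I|$. When condition 2 holds, McDiarmid's inequality bounds the failure probability by $2e^{-\Omega(|I|/n^2)}$. A union bound shows that the outcome is good with probability at least $0.99$.

For a tuple $\mathbf i$ of $m$ distinct indices, put
$$p_b(\mathbf i)=N^{-m}\frac{P_b(x_{\mathbf i})}{\bar U^m(x_{\mathbf i})},\qquad p(\mathbf i)=N^{-m}\frac{U'^m(x_{\mathbf i})}{\bar U^m(x_{\mathbf i})}.$$
Then
$$\mathbb E\sum_{\mathbf i}p_b\log_+(p_b/p)\le\mathrm{KL}(P_b\|U'^m)+1\le4\delta^2m.$$
By Markov's and Chebyshev's inequalities, we can fix $x_1,\dots,x_N$ so that, for both $b$:

- the sum above is at most $40\delta^2m$;
- the outcome is good with conditional probability at least $1/2$;
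- $Z:=N^{-1}\sum_iU'(x_i)/\bar U(x_i)$ is within $1/m$ of $1$.

Condition on goodness, and let $\mathcal Q_b$ be the resulting family of distributions $\hat D$ on $[N]$. By conditions 1 and 3, the given tester, composed with $i\mapsto x_i$, has error below $0.4$ on $(\mathcal Q_0,\mathcal Q_1)$ under Huber contamination at rate $\gamma/2$.

### 6.4 Putting It All Together

*Proof of Theorem 1.1.* Draw $\hat D$ from the conditioned law on side $b$, and then draw $m$ elements of $I$ without replacement. A tuple $\mathbf i$ has probability at most
$$2\,\mathbb E_{\nu_b}\prod_{j=1}^m\frac{D(x_{i_j})}{B\bar U(x_{i_j})}\cdot\Big(\frac B{(1-2/m)N}\Big)^m\le20\,p_b(\mathbf i).$$
The product law with marginal $U'(x_i)/(NZ\bar U(x_i))$ gives $\mathbf i$ probability at least $p(\mathbf i)/3$. So our sample has divergence at most $\log60+800\delta^2m$ from this product law, which is the same for both $b$.

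By Fact 2.1, the samples on the two sides can each be coupled to one common sample at expected Hamming cost $21\delta m$. Passing to sampling with replacement costs at most $m\cdot m^2/|I|\le\delta m$ on each side. Hence $\mathcal Q_0,\mathcal Q_1$ have a $44\delta$-coupling of length $m$, and so a $\delta_0$-coupling.

Since $\log N=O(L+\log m)$, our choice of $m$ ensures that $m\ge\Gamma^{C_2}n^{1+5/r}\log^3N$. Theorem 5.1, applied on the domain $[N]$, now contradicts the last sentence of Section 6.3. ∎

*Proof of Corollaries 1.2 and 1.3.* Apply Theorem 1.1(b) with $\varepsilon=\gamma/4$ and slack $\gamma/2$.

For privacy, compute the Hamming distance from the data to the set on which the strong tester answers $1$. This score has sensitivity $1$. With probability at least $0.9$, it exceeds $\varepsilon M$ under $\mathbf H_0$, and with probability at least $0.9$ it equals $0$ under $\mathbf H_1$. Add Laplace noise of scale $1/\alpha$ and compare the result with $\varepsilon M/2$.

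For learning, the strong tester forces every coupling of $\mathbb ED^M$ and $D_0^M$ to have $d_H>\varepsilon M$ with probability at least $0.8$. By Fact 2.1, the divergence is at least $2(\gamma/5)^2M\ge\gamma^2M/20$. ∎

## 7 Lower Bound on Large Domains

*Proof of Theorem 1.4.* A random linear code of rate $1/2$, together with a random shift, gives cosets $\mathcal C_0,\mathcal C_1\subset\mathbb F_2^N$ at distance greater than $N/10$. The uniform distribution on each coset is $\lfloor N/10\rfloor$-wise uniform.

For $g\in\mathcal C_b$ and $s_1,\dots,s_N\in\mathbb F_2^N$, let $\mathcal P_b$ contain the law of
$$(i,\ c,\ g_i,\ s_i+cg),\qquad(i,c)\text{ uniform in }[N]\times\{0,1\}.$$
The domain has $4N2^N$ elements.

Under TV contamination at rate $0.02$, at least $N/2$ indices keep mass at least $1/(4N)$ on both of their points. With probability $0.9$, a sample of size $O(\sqrt N)$ contains both points of some index. The sum of their last coordinates is $g$.

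List all pairwise sums of last coordinates that lie in $\mathcal C_0\cup\mathcal C_1$. The true $g$ disagrees with the third coordinate of a fresh sample with probability at most $0.02$. A word in the other coset disagrees with probability at least $0.08$. So $O(\log N)$ further samples identify the correct coset.

For the lower bound, choose $g\in\mathcal C_b$ and all the $s_i$ uniformly, and let $M\le N/500$. With probability at least $0.9$, at most $0.01M$ samples repeat an earlier index. The adaptive adversary replaces these by a fixed point. In the remaining samples, the third and fourth coordinates are independent and uniform under both hypotheses. The two error probabilities therefore sum to at least $0.9$. ∎
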